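\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[width=16cm]{geometry}
\usepackage{hyperref}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\hd}{\mathsf{h}}
\newcommand{\tl}{\mathsf{e}}
\newcommand{\one}{\mathbf{1}}

\title{Hierarchies of blocks and continuous conditional probabilities;
the metric universality of $g$-measures and $C^1$ expanding maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
We prove that every ergodic automorphism with entropy strictly between $0$ and
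$\log k$ is isomorphic to the unique $g$-measure of a continuous positive
$g$-function on $k$ letters. This settles the problem of representing ergodic
automorphisms by uniform martingales with a finite alphabet. We also show that
the natural extensions of ergodic Lebesgue-preserving $C^1$ expanding circle maps
are exactly the ergodic automorphisms of finite positive entropy. No modulus of
continuity can be prescribed for the $g$-function.
\end{abstract}

\section{Introduction}

\subsection{Continuous conditional probabilities and the realization problem}

Our subject is the metric type of stationary processes in which the conditional
law of the present depends continuously on the past. They are known as chains
with complete connections, as $g$-measures~\cite{Ke72}, and as uniform
martingales~\cite{Ka90}. By Krieger's theorem~\cite{Kr70}, every ergodic
automorphism of finite entropy is isomorphic to a finite-valued process, but the
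conditional law of this process is merely measurable. Which automorphisms remain
if we require it to be continuous, or continuous and positive? In smooth
dynamics, the corresponding problem is to describe the $C^1$ expanding circle
maps that preserve Lebesgue measure.

A good modulus of continuity leaves only Bernoulli automorphisms
(see~\cite{W75,JOP12}). Without a modulus, a number of separate examples are
known. Kalikow~\cite{Ka90} found a uniform martingale that is a $K$-process and
is not Bernoulli. Bramson and Kalikow~\cite{BK93} found a continuous positive
$g$-function with several $g$-measures. Quas~\cite{Q96a,Q96b} constructed
Lebesgue-preserving $C^1$ expanding maps that are not ergodic, or are ergodic but
not weakly mixing. Berger, Conache, Johansson, and \"Oberg~\cite{BCJO} showed
that even a unique $g$-measure can fail to be weakly mixing.

The general results closest to ours either pass to an extension or use infinitely
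many letters. Kalikow, Katznelson, and Weiss~\cite{KKW92} extended every
zero-entropy system to a uniform martingale. Kalikow~\cite{Ka12} extended every
aperiodic automorphism to a uniform martingale on an \emph{infinite} alphabet,
and obtained an isomorphism for automorphisms of positive entropy with the weak
Pinsker property. Austin~\cite{A18} has since proved that property for all
ergodic automorphisms. To our knowledge, the problem for finite alphabets has
remained open, even without positivity or uniqueness.

We prove that entropy is the only obstruction (Theorem~\ref{main}).
{\it Every ergodic automorphism $T$ with $0<h(T)<\log k$ is isomorphic to the
unique $g$-measure of a continuous positive $g$-function on $k$ letters, and to
the natural extension of a Lebesgue-preserving $C^1$ expanding circle map of
degree~$k$.} In particular, all $K$-automorphisms of finite positive entropy
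occur, and so do all ergodic Pinsker factors. By contrast, the realization
problem for volume-preserving $C^\infty$ diffeomorphisms is answered negatively in
the recent preprint~\cite{O26}. We make no claim about volume-preserving
diffeomorphisms.

Our coding resembles an idea of Vershik and Zatitskiy~\cite{VZ}. To realize all
ergodic automorphisms on one adic graph, they cut the orbits into a hierarchy of
finite blocks, color the blocks by their names, and then get rid of the colors:
after a thinning, the colors are recorded in the arrangement of ordered pairs.
We also record the names of blocks in ordered pairs. Here the pairs are $01$ and
$10$, placed in an otherwise fixed process, and each level of the hierarchy has
its own thin set of places. Two new difficulties arise. Positivity and continuity
allow us only to bias the order of a pair, and the bias must tend to zero with
the level. Moreover, at each level the preferred order must be computed from a
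bounded part of the past. We therefore let each level receive its instructions
from the next one through a noisy channel. The capacities of these channels tend
to zero, and Austin's theorem makes the messages small enough to pass.

The use of weak long-range biases to sustain stronger short-range ones comes
from~\cite{BK93}; see also~\cite{BCJO}. The relevance of the weak Pinsker property
was seen in~\cite{Ka12}, and its iteration is studied in~\cite{Be}. The passage
from $g$-functions to circle maps follows~\cite{Q96a}.

\subsection{$g$-measures, Bernoulli splittings, noisy channels}

Fix $k\ge2$, put $\A=\{0,\dots,k-1\}$, and let $(\sigma x)_t=x_{t+1}$. A
\emph{past} is a left-infinite sequence $p=(\dots,p_{-2},p_{-1})$ of letters. We
put $\theta(p)=\sum_{j\ge1}p_{-j}k^{-j}\in[0,1]$. Intervals of time are intervals
of integers.

\begin{definition}
A \emph{regular $g$-function} is a continuous function $g(a\mid p)>0$ of a letter
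and a past with $\sum_a g(a\mid p)=1$. It is \emph{circular} if $g(a\mid p)$ is a
continuous function of the point $\theta(pa)\in\mathbb R/\Z$. A
\emph{$g$-measure} is a shift-invariant probability measure $\nu$ on $\A^\Z$ with
$\nu(x_0=a\mid x_{<0})=g(a\mid x_{<0})$ almost surely.
\end{definition}

We use the following results.
\begin{itemize}
\item \textbf{Ornstein}~\cite{Or74}. Bernoulli automorphisms of equal entropy are
isomorphic, and factors of Bernoulli automorphisms are Bernoulli.
\item \textbf{Austin}~\cite{A18}. For every ergodic $T$ and every $r>0$, we have
$T\cong Y\times B$ with $h(Y)<r$ and $B$ Bernoulli (possibly trivial).
\item \textbf{Thouvenot}~\cite{Th75}. Let $Y$ be ergodic and $B$ Bernoulli, both
of finite entropy. Every factor of $Y\times B$ that contains the factor $Y$ is
isomorphic to $Y\times B'$ with $B'$ Bernoulli.
\item \textbf{Walters}~\cite{W75}. A regular $g$-function with exponentially
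decreasing variations has a unique $g$-measure, and this measure is Bernoulli.
\item \textbf{Shannon}~\cite{Sh48}. Consider the channel that multiplies each
input $\pm1$ by an independent random sign of mean $\eps$, and put
$$I(\eps)=\tfrac12\big[(1+\eps)\log(1+\eps)+(1-\eps)\log(1-\eps)\big].$$
If $r<I(\eps)$, then any set of at most $e^{rM}$ messages has a code of length $M$
whose maximal probability of decoding error tends to $0$ as $M\to\infty$.
\end{itemize}

\section{Skeletons, ordered pairs, and the associated $g$-functions}

\subsection{A reference chain}

Put $a_0=0$ and $a_1=k-1$. The following cutoffs will make our functions
circular.

\begin{lemma}\label{cut}
For $L\ge4$ and $i=0,1$, there is a function $\psi^i_L(p)\in[0,1]$, continuous as
a function of $\theta(p)\in[0,1]$ and with exponentially decreasing variations,
such that
\begin{itemize}
\item[\rm(a)] $\psi^i_L(p)=1$ if $p$ ends with $L+1$ letters $a_i$, and
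$\psi^i_L(p)=0$ if $p$ does not end with $L$ letters~$a_i$;
\item[\rm(b)] $\psi^i_L(p)=\psi^i_L(p')$ if $p$ and $p'$ have a common suffix
containing $010$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\xi_1,\xi_2,\dots$ be independent fair bits. Let $\pi_0$ and $\pi_1$ be the
laws of the numbers with $k$-ary digits
$$a_0^L\,11\,\xi_1\xi_1\xi_2\xi_2\dots\qquad\text{and}\qquad
a_1^L\,00\,\xi_1\xi_1\xi_2\xi_2\dots$$
Put $\psi^0_L(p)=\pi_0[\theta(p),1]$ and $\psi^1_L(p)=\pi_1[0,\theta(p)]$. The
mass of a $k$-adic interval is exponentially small in its rank. This gives
continuity and the bound on variations, and (a) follows from the position of the
supports. The digit sequences above never contain $010$, so a $k$-adic interval
whose word contains $010$ has mass zero. This gives~(b).
\end{proof}

For $0\le\kappa<1$, define
$$g_\kappa(a\mid p)=\frac1k+\kappa\sum_{i=0,1}\psi^i_4(p)
\Big(\one_{a=a_i}-\frac1k\Big).$$

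\begin{lemma}\label{ref}
The function $g_\kappa$ is regular and circular. Its unique $g$-measure
$\nu_\kappa$ is Bernoulli. Both $\nu_\kappa$ and its entropy $h_\kappa$ are
continuous in $\kappa$. We have $h_0=\log k$ and $h_\kappa\to0$ as $\kappa\to1$.
\end{lemma}

\begin{proof}
At most one term of the sum is nonzero, so $g_\kappa\ge(1-\kappa)/k$. The value at
a letter $a$ when $\theta(p)=1$ equals the value at $a+1\bmod k$ when
$\theta(p)=0$, so $g_\kappa$ is circular. Walters' theorem applies. Uniqueness and
compactness give the weak continuity of $\nu_\kappa$, and hence the continuity of
$h_\kappa=-\int\log g_\kappa\,d\nu_\kappa$.

Let $U$ be the event that the past ends with $a_0^5$ or $a_1^5$, and let
$r=\nu_\kappa(U)$. From any past, $U$ holds five steps later with probability at
least $k^{-5}$: repeat the last letter if it is $a_1$, and write zeros otherwise.
From a past in $U$, this probability is at least $\kappa^5$. Thus
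$r\ge\kappa^5r+k^{-5}(1-r)$, and $r\to1$ as $\kappa\to1$. On $U$ the last letter
is repeated with probability at least $\kappa$, so $h_\kappa\to0$.
\end{proof}

\subsection{The skeleton and the signs}

Consider the \emph{head} $\hd$ and the two \emph{tails} $\tl^\pm$:
$$\hd=11110100,\qquad \tl^+=01\,010,\qquad \tl^-=10\,010.$$
The tails differ only in the order of a pair.

\begin{definition}
A time $t$ is a \emph{mark} of $x\in\A^\Z$ if a head ends at $t$. It is an
\emph{$n$-mark}, or a mark of level $n\ge1$, if the previous mark is $t-n-7$. An
$n$-mark followed by $\tl^\pm$ is an \emph{$n$-slot} with \emph{sign} $s_t=\pm1$.
The \emph{skeleton} $\Sigma$ of $x$ is obtained by replacing every occurrence of
$\hd\tl^-$ with $\hd\tl^+$. A \emph{token} is the word $x_{(t,t']}$ between
consecutive marks $t<t'$.
\end{definition}

Each of the words $\hd,\hd\tl^+,\hd\tl^-$ ends with $0$ and contains $1111$ only
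as a prefix. Hence no head begins strictly inside one of them. It follows that
marks are at least $8$ apart, and that the tail of a slot meets no head and no
other such tail. Changing signs therefore preserves the marks and the slots. The
skeleton is a sliding block code of $x$. If $t$ is a mark, then $x_{\le t}$
carries the same information as $\Sigma_{\le t}$ together with the signs of the
slots before~$t$.

\begin{lemma}\label{blind}
For all $t$, the numbers $\psi^i_L(x_{\le t})$ and $g_\kappa(x_t\mid x_{<t})$ do
not depend on the signs. If $t$ lies in the tail of a slot, then
$g_\kappa(x_t\mid x_{<t})=1/k$.
\end{lemma}

\begin{proof}
If $t$ is a mark or lies in the tail of a slot, then $x_{\le t}$ does not end with
four equal letters, whatever the signs, so $\psi^i_L(x_{\le t})=0$. For other $t$,
the last tail before $t$, if there is one, is complete and ends with $010$. Now
apply Lemma~\ref{cut}(b). The assertions about $g_\kappa$ follow.
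\end{proof}

Since $\hd$ contains $010$, under $\nu_\kappa$ the token following a mark is
independent of the past. Denote its law by $P$ and the law of its skeleton by
$\bar P$. By Lemma~\ref{blind}, two tokens that differ only in the sign of the
initial tail have the same $P$-probability.

\subsection{Biasing the order of the pairs}

Suppose that for every $n$ we are given the following data.
\begin{itemize}
\item A \textbf{command} $F_n(t)\in\{\pm1\}$, defined at $n$-marks $t$ by a fixed
function of $x_{(t-\ell_n,t]}$. We take $\ell_n$ so large that this word also
shows whether $t$ is an $n$-mark.
\item An \textbf{amplitude}
\begin{equation}\label{amp}
A_n(t)=\alpha_n\big(1-\psi^0_{L_n}-\psi^1_{L_n}\big)(x_{\le t-\ell_n}),
\qquad 0<\alpha_n\le\tfrac12,\quad \alpha_n\to0.
\end{equation}
By Lemma~\ref{blind}, it depends only on $\Sigma_{\le t}$.
\end{itemize}
The \emph{bias} at an $n$-mark is $b=A_nF_n$. At a mark with no predecessor we put
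$b=0$.

Let $\omega(v)=\pm k^{|v|-5}$ if $v$ is a nonempty prefix of $\tl^\pm$, and let
$\omega(v)=0$ for all other words. Suppose that a past $p$ ends with $\hd v$, where
$v$ is a proper, possibly empty, prefix of $\tl^+$ or $\tl^-$. With $b$ the bias at
this mark, put
\begin{equation}\label{g}
g(a\mid p)=g_\kappa(a\mid p)\,\frac{1+b\,\omega(va)}{1+b\,\omega(v)}.
\end{equation}
For all other pasts, put $g=g_\kappa$.

\begin{proposition}\label{gprop}
The function $g$ is a regular circular $g$-function, and $g\ge(1-\kappa)/3k$. An
invariant measure $\nu$ is a $g$-measure if and only if marks occur almost surely
and the following two conditions hold, given a past $x_{\le0}$ with a mark at $0$.
\begin{itemize}
\item[\rm(G1)] The skeleton of the next token has law $\bar P$.
\item[\rm(G2)] Given also this skeleton, if $0$ is a slot, then $s_0$ has
mean~$b$.
\end{itemize}
Under every $g$-measure, $\Sigma$ has the same law as under $\nu_\kappa$, and
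\begin{equation}\label{ent}
h(\nu)=h_\kappa-\sum_n\E\big[\one_{\{0\text{ is an $n$-slot}\}}\,I(A_n(0))\big].
\end{equation}
\end{proposition}

\begin{proof}
In \eqref{g} we have $g_\kappa=1/k$ and $\frac1k\sum_a\omega(va)=\omega(v)$, so
$\sum_ag(a\mid p)=1$. The fraction in \eqref{g} lies in $[1/3,3]$.

Write $g=g_\kappa\prod_n\Gamma_n$, where $\Gamma_n$ is this fraction if the mark
has level $n$, and is $1$ otherwise. The function $\Gamma_n$ equals $1$ outside
finitely many disjoint cylinders, obtained by fixing $va$ and the $\ell_n$
preceding letters. On each of them, it is a continuous function on the
corresponding $k$-adic interval. It equals $1$ at both endpoints, because the
amplitude vanishes there. So $\Gamma_n$ is continuous on the circle. At any point
at most one $\Gamma_n$ differs from $1$, and $|\Gamma_n-1|\le4\alpha_n$. Hence the
product converges uniformly and $g$ is circular.

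Along a token, the fractions in \eqref{g} telescope. Thus $g$ assigns to a token
$w$ the probability $P(w)(1\pm b)$ if $w$ begins with $\tl^\pm$, and $P(w)$
otherwise. This is (G1) and (G2), and positivity makes marks occur almost surely.
Conversely, the conditional law of a letter is determined by the conditional law
of the token that follows the last mark. This proves the equivalence.

By (G1), the skeleton tokens following a mark are independent with law $\bar P$.
By Kac's formula, this determines the stationary law of $\Sigma$. Finally,
$h(\nu)=-\int\log g\,d\nu$. By Lemma~\ref{blind}, the factor $g_\kappa$ contributes
$h_\kappa$. By stationarity and telescoping, the remaining factor contributes
$-\E[\one_{\{0\text{ is a slot}\}}\log(1+bs_0)]$. Now (G2) gives~\eqref{ent}.
\end{proof}

The entropy \eqref{ent} does not involve the values of the commands. We can
therefore fix it first and use the commands to control the metric type.

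\section{Realization of Bernoulli splittings by a hierarchy of blocks}

Let $T$ be ergodic with $0<h(T)<\log k$. Choose $0<\eps\le1/2$ with
$I(\eps)<\log k-h(T)$, and put $\eps_n=2^{-n}\eps$. Let $\rho_n>0$ be the
$\nu_\kappa$-probability that $0$ is an $n$-slot. By Lemma~\ref{ref} and the
intermediate value theorem, we can fix $\kappa$ so that
\begin{equation}\label{tune}
h_\kappa-\sum_n\rho_nI(\eps_n)=h(T).
\end{equation}
From now on, $\Sigma$ has the law of the skeleton under this $\nu_\kappa$. It is a
nontrivial factor of a Bernoulli process, so it is Bernoulli and $h(\Sigma)>0$.

\subsection{Joining the automorphism with the skeleton}

Applying Austin's theorem repeatedly, write
$$T\cong Y_1\times B,\qquad Y_{n-1}\cong Y_n\times B_n\quad(n\ge2),$$
where $B$ and all $B_n$ are Bernoulli and
\begin{equation}\label{small}
h(Y_1)<h(\Sigma),\qquad h(Y_n)<\tfrac15\rho_nI(\eps_n)\quad(n\ge1).
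\end{equation}
Let $y^n$ be a finite-valued process generating $Y_n$, and let $\beta^n$ be a
finite-valued independent process generating $B_n$. We regard all of them as
defined on $Y_1$. The processes $\beta^2,\beta^3,\dots$ are jointly independent,
and their total entropy is at most $h(Y_1)$. Add an independent Bernoulli system
$B_1$, with process $\beta^1$, so that the total entropy becomes $h(\Sigma)$. Fix
an isomorphism $\Theta$ from $\prod_{n\ge1}B_n$ onto the skeleton process.

For any sequence of integers $D=(D_n)$ with $D_1=0$, define on $Y_1\times B_1$
\begin{equation}\label{join}
\Sigma=\Theta(\beta^1,\sigma^{D_2}\beta^2,\sigma^{D_3}\beta^3,\dots),
\qquad m^n=\sigma^{D_n}y^n.
\end{equation}
We call $m^n$ the \emph{message of level $n$}. The law of $\Sigma$ and the law of
each $m^n$ do not depend on $D$, although their joint law may. The shifts will let
the skeleton display $\beta^n$ before it is needed.

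\begin{lemma}\label{code}
For $n\ge2$ and $\zeta>0$, there are $R$ and a map $\Phi$ such that, for
every~$D$,
$$\Pp\Big(\Phi\big(m^n_{[-R,R]},\Sigma_{[-R,R]}\big)\ne
m^{n-1}_{D_n-D_{n-1}}\Big)<\zeta.$$
\end{lemma}

\begin{proof}
The letter on the right is $y^{n-1}_{D_n}$. It is a fixed measurable function of
the pair $(m^n,\sigma^{D_n}\beta^n)$, whose law does not depend on $D$. Approximate
it, with error less than $\zeta/2$, by a function of finitely many coordinates.
Each coordinate of $\sigma^{D_n}\beta^n$ is a fixed measurable function of
$\Sigma$. Approximate the coordinates that are used by functions of finitely many
letters of $\Sigma$, with total error less than $\zeta/2$.
\end{proof}

\subsection{One level of the hierarchy}\label{level}

Level $n$ depends on a large integer $q=q_n$. For $n\ge2$, it also uses the encoder
of level $n-1$, a map $\Phi$ from Lemma~\ref{code}, an integer $r$, and a tolerance
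$\delta$. Fix a default letter in each message alphabet.

\smallskip\noindent\textbf{Blocks.}
Choose integers $j$ and $K$. A time $u$ is an \emph{$n$-tick} if the last $j$-mark
$u'\le u$ satisfies $u-u'\in\{0,q,\dots,Kq\}$. This is decided by a bounded part
of the past. The blocks are the intervals $(u,u+q]$ following ticks. A time $t$ is
\emph{$n$-regular} if the ticks in $[t-3q,t+3q]$ are exactly the points of one
residue class modulo $q$ in this interval. The probability of a $j$-mark is
positive and tends to $0$ with $j$. Taking first $j$ and then $K$ large, we make
the probability that $0$ is not regular at most $q^{-2}$. Then the number $Z$ of
ticks in $[-q,-1]$ satisfies
\begin{equation}\label{Z}
\E|Z-1|\le1/q.
\end{equation}

\smallskip\noindent\textbf{Colors.}
Put $M=\lfloor\rho_nq/2\rfloor$. By \eqref{small} and the Shannon--McMillan
theorem, with probability tending to $1$ the word $m^n_{[-q,q]}$ lies in a set of
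at most $\exp\big((2q+1)\rho_nI(\eps_n)/5\big)$ words. Let $V$ be the set of their
subwords of length $q$. Then $\limsup_q M^{-1}\log|V|\le\frac45I(\eps_n)$. Take a
Shannon code $c\colon V\to\{\pm1\}^M$ for the channel with parameter $\eps_n$, and
extend $c$ arbitrarily to all words of length $q$.

For a message sequence $m$ and an $n$-mark $t$, let $u$ be the last $n$-tick in
$[t-q,t)$, and let $i-1$ be the number of $n$-slots in $(u,t)$. Define the
\emph{encoder}
$$E_n(\Sigma,m)(t)=c\big(m_{(u,u+q]}\big)_i.$$
If $u$ does not exist or $i>M$, the value is $+1$. To \emph{decode} an interval of
length $q$ is to apply the decoder of $c$ to the signs of its first $M$ slots of
level $n$. If there are fewer slots, the result is the default word.

\smallskip\noindent\textbf{Commands.}
Let $n\ge2$. A word of length $q$ is \emph{typical} if the empirical law of its
subwords of length $2r+1$ is within $\delta$, in total variation, of the law of
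$m^{n-1}_{[-r,r]}$. Such words exist for large $q$; fix one.

At an $n$-tick $u$, form a \emph{forecast} $W_u$, a word on $(u,u+q]$, as follows.
Decode the interval $(u-q,u]$, obtaining a word $z$ on it. Put
$$W_u(t+q)=\Phi\big(z_{[t-R,t+R]},\Sigma_{[t-R,t+R]}\big)
\quad\text{whenever }[t-R,t+R]\subset(u-q,u],$$
and use the default letter in the remaining $2R$ places. If the result is not
typical, replace it by the fixed typical word. Extend $W_u$ to $\Z$ by the default
letter. At an $(n-1)$-mark $t$, let $u$ be the last $n$-tick in $[t-q,t)$ and put
$$F_{n-1}(t)=E_{n-1}(\Sigma,W_u)(t).$$
If there is no such tick, put $F_{n-1}(t)=+1$.

\begin{remark}\label{causal}
The forecast $W_u$ is determined by the past at the first mark after $u$. Hence,
for a suitable $\ell_{n-1}$, the command $F_{n-1}(t)$ is a function of
$x_{(t-\ell_{n-1},t]}$. It involves only the skeleton and the signs \emph{of level
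$n$} in this interval.
\end{remark}

\begin{lemma}\label{step}
Given $r$ and $\delta$, one can choose $\Phi$ so that the following holds for all
large $q$ and all $D$ with $D_n-D_{n-1}=q$. Give each $n$-slot $t$ the sign
$\eta_tE_n(\Sigma,m^n)(t)$, where the $\eta_t$ are independent signs of mean
$\eps_n$, independent of $Y_1\times B_1$. Then each of the following events has
probability less than $\delta$:
\begin{itemize}
\item[\rm(i)] decoding the block of the last $n$-tick in $[-q,-1]$ fails to give
$m^n_0$ at position~$0$;
\item[\rm(ii)] $0$ is an $(n-1)$-mark and
$F_{n-1}(0)\ne E_{n-1}(\Sigma,m^{n-1})(0)$.
\end{itemize}
For $n=1$, only {\rm(i)} is asserted and $D$ is arbitrary.
\end{lemma}

\begin{proof}
As $q\to\infty$, the following events have probability tending to $1$. Each
concerns only $\Sigma$ or only $m^n$, so the convergence is uniform in $D$.
\begin{itemize}
\item The time $0$ is $n$-regular.
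\item Every interval of length $q$ containing $0$ or $-q$ has at least $M$ slots of
level $n$ (by the pointwise ergodic theorem).
\item On every such interval, the word of $m^n$ belongs to $V$.
\end{itemize}
Assume these events, and let $u$ be the tick in $[-q,-1]$. The blocks $(u-q,u]$ and
$(u,u+q]$ contain $-q$ and $0$, respectively. Conditionally on $Y_1\times B_1$,
their first $M$ signs of level $n$ are channel outputs of the correct codewords.
So both blocks are decoded correctly with probability tending to $1$. This
proves~(i).

Let $\mathcal E$ be the set of $t$ at which $\Phi$, applied to $(m^n,\Sigma)$
around $t-q$, does not give $m^{n-1}_t$. This is a stationary random set of density
less than $\zeta$. If $(u-q,u]$ is decoded correctly, then the forecast, before the
test of typicality, agrees with $m^{n-1}$ on $(u,u+q]$ except on $\mathcal E$ and
at $2R$ places.

By Markov's inequality, $|\mathcal E\cap[-q,q]|\le\sqrt\zeta\,(2q+1)$ with
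probability at least $1-\sqrt\zeta$. By the ergodic theorem, with probability
tending to $1$ the word of $m^{n-1}$ on every interval of length $q$ containing $0$
is typical with tolerance $\delta/2$. If $3(2r+1)\sqrt\zeta<\delta/4$ and $q$ is
large, then on these events the forecast passes the test.

By \eqref{Z}, the ticks have density at most $2/q$. So with probability tending to
$1$ there is no tick within distance $q_{n-1}+R+1$ of $0$. With probability at
least $1-(2q_{n-1}+1)\zeta$, the set $\mathcal E$ misses $[-q_{n-1},q_{n-1}]$. On
all these events, $W_u=m^{n-1}$ on $[-q_{n-1},q_{n-1}]$, which contains all the
message positions read by $E_{n-1}$ at time $0$. Choosing first $\zeta$ small and
then $q$ large proves~(ii).
\end{proof}

\subsection{The choice of parameters}\label{param}

Two auxiliary objects enter the choice. The first is used to recover $Y_1$. Since
$y^n,\beta^2,\dots,\beta^n$ generate $Y_1$, there is $J_n$ such that $y^1_0$
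coincides, with probability at least $1-1/n$, with a function of
$y^n_{[-J_n,J_n]}$ and $\beta^2,\dots,\beta^n$.

The second is used for uniqueness. Suppose that $E_N$ and the $F_j,A_j$ with $j<N$
are known. Given a skeleton $\Sigma$, a sequence $m$, and signs $\eta_t$, form a
sequence $\tilde x$ with skeleton $\Sigma$ by assigning signs downward in the
level:
$$s_t=+1\ \text{ at levels above }N,\qquad
s_t=\eta_tE_N(\Sigma,m)(t)\ \text{ at level }N,\qquad
s_t=\eta_tF_j(t)\ \text{ at level }j<N.$$
Let $f$ be one of the finitely many $\{0,1\}$-valued functions of $x_{[-N,N]}$, and
put $\tilde f(\Sigma,m,\eta)=f(\tilde x)$. Choose $r_N$ so that all these
$\tilde f$ use only coordinates and slots in $[-r_N+\sum_{j<N}\ell_j,\,r_N]$. Let
$\Lambda_f(\Sigma,m)$ be the mean of $\tilde f$ over independent $\eta_t$, with
mean $\eps_N$ at $N$-slots and mean $A_j(t)$ at $j$-slots for $j<N$. Put
$$\varphi_f(m)=\E_\Sigma\,\Lambda_f(\Sigma,m),\qquad
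\lambda_f(i,m)=\E_\Sigma\big[\Lambda_f(\sigma^i\Sigma,m)\bigm|
0\text{ is a mark}\big].$$
These functions depend on $m$ only through $m_{[-r_N,r_N]}$. Since $\Sigma$ is
mixing,
$$\Delta_N(i):=\max_{f,m}|\lambda_f(i,m)-\varphi_f(m)|\longrightarrow0
\qquad(i\to\infty).$$

We now proceed by induction. At stage $1$, take $\delta_1=1/(J_1+1)$ and build level
$1$ by Lemma~\ref{step}. Before stage $n\ge2$, we know $E_{n-1}$ and the $F_j,A_j$
with $j\le n-2$. Thus $r_{n-1}$ and $\Delta_{n-1}$ are defined. Choose $\delta_n>0$
with
\begin{equation}\label{delta}
\delta_n\le\frac{\delta_{n-1}}{8\,q_{n-1}\,\ell_1\cdots\ell_{n-2}},\qquad
\delta_n\,(J_n+r_{n-1}+1)\le\frac1n.
\end{equation}
Apply Lemma~\ref{step} with $r=r_{n-1}$ and $\delta=\delta_n$, taking $q_n>q_{n-1}$
so large that also
\begin{equation}\label{mix}
r_{n-1}+\sum_{i=1}^{q_n}\Delta_{n-1}(i)\le\delta_nq_n.
\end{equation}
This defines $E_n$, $F_{n-1}$, and $\ell_{n-1}$. Put $D_n=D_{n-1}+q_n$.

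It remains to choose $A_{n-1}$. As $L_{n-1}\to\infty$, the cutoff factor in
\eqref{amp} tends to $1$ in probability, because long constant runs are improbable.
The function $I$ is continuous and strictly increasing. So for large $L_{n-1}$
there is $\alpha_{n-1}\in[\eps_{n-1},2\eps_{n-1}]$ with
\begin{equation}\label{amp1}
\E\big[\one_{\{0\text{ is an $(n-1)$-slot}\}}\,I(A_{n-1}(0))\big]
=\rho_{n-1}I(\eps_{n-1}),
\end{equation}
and $\alpha_{n-1}\to\eps_{n-1}$ as $L_{n-1}\to\infty$. Take $L_{n-1}$ so large that
\begin{equation}\label{amp2}
\E\big[\one_{\{0\text{ is an $(n-1)$-slot}\}}\,|A_{n-1}(0)-\eps_{n-1}|\big]
\le\delta_n.
\end{equation}
This completes the induction and defines $g$ by \eqref{g}. By \eqref{ent},
\eqref{tune}, and \eqref{amp1}, every $g$-measure has entropy $h(T)$.

\section{Metric universality}

\subsection{Construction of the $g$-measure}

\begin{proposition}\label{exist}
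There is a $g$-measure $\nu$ such that $(\A^\Z,\nu,\sigma)$ is isomorphic to $T$.
\end{proposition}

\begin{proof}
Let $(\xi_t)$ be an independent sequence with $\Pp(\xi_t=i)=2^{-i}$ for $i\ge1$. It
generates a Bernoulli system $B_0$ of finite entropy. We work on
$Y_1\times B_1\times B_0$, with $\Sigma$ and $m^n$ given by \eqref{join}. At an
$n$-slot $t$, let $\eta_t=+1$ if the $\xi_t$th binary digit of $(1+A_n(t))/2$ is
$1$, and let $\eta_t=-1$ otherwise. Given $Y_1\times B_1$, these signs are
independent with means $A_n(t)$. Call $\eta_tE_n(\Sigma,m^n)(t)$ the \emph{ideal}
sign at~$t$.

The events in Lemma~\ref{step} involve only the $n$-slots in $[-2q_n,q_n]$. By
\eqref{amp2} and \eqref{delta}, changing the means from $\eps_n$ to $A_n(t)$
changes their probabilities by at most $4q_n\delta_{n+1}\le\delta_n$. So for the
ideal signs, both probabilities are less than $2\delta_n$.

\smallskip\emph{The process.}
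Let the $N$th approximation have the ideal signs at level $N$ and, successively for
$n=N-1,\dots,1$, the signs $\eta_tF_n(t)$ at level $n$. This is well defined by
Remark~\ref{causal}. By (ii), the $N$th and $(N+1)$st approximations differ at level
$N$ on a set of density at most $2\delta_{N+1}$. One sign of level $n+1$ affects at
most $\ell_n$ commands of level $n$. Hence at each level $n\le N$ they differ with
density at most
$$2\delta_{N+1}\,\ell_1\cdots\ell_{N-1}\le\frac{\delta_N}{4q_N}.$$
By the Borel--Cantelli lemma, every sign stabilizes. We obtain a stationary process
$x$ with skeleton $\Sigma$, a factor of $Y_1\times B_1\times B_0$, such that
\begin{equation}\label{fix}
s_t=\eta_tF_n(t)\quad\text{at every $n$-slot }t.
\end{equation}
Its signs of level $n$ differ from the ideal ones with density at most
$\delta_n/2q_n$.

\smallskip\emph{Its conditional probabilities.}
Let $X$ be the past $x_{\le0}$ if $0$ is a mark, and a constant otherwise. If $0$ is
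a mark, the signs before $0$ in the $N'$th approximation are functions of
$\Sigma_{\le0}$, $\xi_{<0}$, and $m^{N'}$. For $N'\ge N$, the message $m^{N'}$ is a
function of $y^N$. Hence, for every $N$, the variable $X$ is a function of
$(\Sigma_{\le0},\xi_{<0},y^N)$. Since $\xi$ is independent of $Y_1\times B_1$, the
Pinsker formula gives, for every $i$,
$$H\big(\Sigma_{[1,i]}\bigm|\Sigma_{\le0},X\big)\ \ge\
H\big(\Sigma_{[1,i]}\bigm|\Sigma_{\le0},y^N\big)\ \ge\
i\,\big(h(\Sigma)-h(Y_N)\big).$$
As $N\to\infty$, the right-hand side tends to
$H(\Sigma_{[1,i]}\mid\Sigma_{\le0})$. So $X$ and $\Sigma_{>0}$ are conditionally
independent given $\Sigma_{\le0}$. This proves (G1). The variable $\xi_0$ is
independent of $(\Sigma,X)$, so \eqref{fix} gives (G2). By
Proposition~\ref{gprop}, the law $\nu$ of $x$ is a $g$-measure.

\smallskip\emph{Its metric type.}
Decoding the level $n$ signs of $x$ gives $m^n_0$ with probability of error at most
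$$2\delta_n+(2q_n+1)\,\frac{\delta_n}{2q_n}\le4\delta_n.$$
All the $\beta^j$ are functions of $\Sigma$, and hence of $x$. By the definition of
$J_n$, the letter $y^1_0$ agrees with a function of $x$ outside a set of measure at
most $1/n+4\delta_n(2J_n+1)$. This tends to $0$ by \eqref{delta}. So the factor
generated by $x$ contains $Y_1$. By Thouvenot's theorem, it is isomorphic to
$Y_1\times B'$ with $B'$ Bernoulli. Its entropy is $h(T)$, so $h(B')=h(B)$, and
Ornstein's theorem gives $Y_1\times B'\cong Y_1\times B\cong T$.
\end{proof}

The test of typicality was included for the sake of the next statement. Whatever
the higher levels transmit, a forecast has the right statistics, and it is made
before the skeleton of its block is known.

\begin{proposition}\label{unique}
The function $g$ has only one $g$-measure.
\end{proposition}

\begin{proof}
Let $\nu$ be any $g$-measure, and let $f$ be the indicator of a cylinder. For large
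$N$, use the notation of Section~\ref{param} and put $c_N=\E\,\varphi_f(m^N)$. This
number does not depend on $\nu$. We show that $\nu(f)-c_N\to0$. Below, $q=q_{N+1}$,
$r=r_N$, and $o(1)$ refers to $N\to\infty$.

At each $n$-slot, define $\eta_t=s_tF_n(t)$. Let $C$ be the event that $0$ is an
$(N+1)$-tick, and let $\tau$ be the first mark after $0$. The event $C$ is
determined by $x_{\le0}$, and the forecast $W_0$ by $x_{\le\tau}$. Since $g$ is
bounded below, $\E[\tau\mid C]$ is bounded independently of $N$. Iterating (G1) and
(G2) gives two facts. Given $x_{\le\tau}$, the subsequent skeleton tokens are
independent with law $\bar P$. Given also these tokens, the $\eta_t$ with $t\ge\tau$
are independent with means $A_n(t)$.

By stationarity and \eqref{Z}, every function $G$ with values in $[0,1]$ satisfies
\begin{equation}\label{palm}
\Big|\sum_{t=1}^q\E\big[\one_C\,G\circ\sigma^t\big]-\E G\Big|\le\frac1q.
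\end{equation}
In particular, $q\,\nu(C)\to1$. Apply \eqref{palm} to $f$. By \eqref{mix} and the
bound on $\tau$, restricting the sum to $\tau+r<t\le q-r$ changes it by $o(1)$. For
these $t$ we make three replacements.

First, suppose that $t$ is $(N+1)$-regular and that no tail of a slot of level
above $N$ meets the window of $f\circ\sigma^t$. On $C$, the commands of level $N$ in
$(0,q]$ are then $E_N(\Sigma,W_0)$, and therefore
$$f(\sigma^tx)=\tilde f(\sigma^t\Sigma,\sigma^tW_0,\sigma^t\eta).$$
The window of $f$ is fixed and $\sum_{n>N}\rho_n\to0$. So by \eqref{palm} the
exceptional $t$ contribute $o(1)$, and we may use the right-hand side for all $t$ in
the sum.

Second, average over $\eta$, given $x_{\le\tau}$ and $\Sigma$. The result is
$\Lambda_f(\sigma^t\Sigma,\sigma^tW_0)$, up to an error of at most
$\min\big(1,\sum|A_N(t')-\eps_N|\big)$, where the sum is over the $N$-slots
$t'\in[t-r,t+r]$. By \eqref{palm}, \eqref{amp2}, and \eqref{delta}, the total error
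is at most $(2r+1)\delta_{N+1}+1/q=o(1)$.

Third, average over the future skeleton, given $x_{\le\tau}$. By the choice of $r$
and Lemma~\ref{cut}(b), the function $\Lambda_f(\sigma^t\Sigma,\cdot\,)$ does not
involve the letters before the head ending at $\tau$. So the average is
$\lambda_f(t-\tau,\sigma^tW_0)$. By \eqref{mix}, we may replace it with
$\varphi_f(\sigma^tW_0)$ at a total cost of $o(1)$.

Restoring the terms with $r<t\le\tau+r$, we obtain
$$\nu(f)=\E\Big[\frac1q\sum_{r<t\le q-r}\varphi_f(\sigma^tW_0)\Bigm|C\Big]+o(1).$$
The word $W_0$ is always typical, so the right-hand side is $c_N+o(1)$.
\end{proof}

\subsection{The universality theorem}

\begin{theorem}[metric universality of $g$-measures and expanding maps]\label{main}
Let $k\ge2$, and let $T$ be an ergodic automorphism of a Lebesgue space. The
following are equivalent.
\begin{itemize}
\item[\rm(1)] Either $0<h(T)<\log k$, or $T$ is Bernoulli with entropy $\log k$.
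\item[\rm(2)] $T$ is isomorphic to the shift with a $g$-measure of a regular
$g$-function on $k$ letters.
\item[\rm(3)] The same holds with a circular $g$-function that has only one
$g$-measure.
\item[\rm(4)] $T$ is isomorphic to the natural extension of a $C^1$ circle map $S$
of degree $k$ that has $S'>1$ and preserves Lebesgue measure.
\end{itemize}
\end{theorem}

\begin{proof}
Propositions~\ref{gprop}--\ref{unique} give (1)$\Rightarrow$(3); for entropy
$\log k$, take $g=1/k$. Clearly (3)$\Rightarrow$(2). The entropy of a $g$-measure is
the mean entropy of the vector $g(\cdot\mid p)$. For regular $g$, it lies in
$(0,\log k]$, and it equals $\log k$ only for the uniform independent process. So
(2)$\Rightarrow$(1).

Coding a map $S$ as in (4) by its $k$ branches gives the regular $g$-function
$1/S'$, and the natural extension becomes $\sigma^{-1}$. Condition (1) is invariant
under inversion, so (4)$\Rightarrow$(1).

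Finally, assume (1) and apply (3) to $T^{-1}$. The map
$x\mapsto\theta(x_{\le0})\bmod1$ presents $(\sigma^{-1},\nu)\cong T$ as the natural
extension of $\theta\mapsto k\theta$ with an invariant measure $\bar\nu$. Since
$0<\min g\le\max g<1$, this measure has full support and no atoms. So its
distribution function $\Psi$ is a homeomorphism of the circle, and
$S(z)=\Psi(k\Psi^{-1}z)$ preserves Lebesgue measure. Regard $g$ as a continuous
function on the circle. For every short arc $U$, the $g$-measure property gives
$\bar\nu(kU)=\int_U g^{-1}\,d\bar\nu$. Hence $S$ is $C^1$, with
$S'=1/(g\circ\Psi^{-1})>1$.
\end{proof}

Recall that a stationary process is a uniform martingale if the conditional law of
$x_0$ given $x_{[-n,-1]}$ converges uniformly, off a null set, as $n\to\infty$.

\begin{corollary}
An aperiodic ergodic automorphism is isomorphic to a uniform martingale with a
finite alphabet if and only if its entropy is finite and positive.
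\end{corollary}

\begin{proof}
Sufficiency follows from Theorem~\ref{main}, and finite entropy is clearly
necessary. If a uniform martingale has zero entropy, its limiting conditional
probabilities are $0$ or $1$. By uniformity, finitely many letters then determine
the next one, so the process is periodic.
\end{proof}

\begin{corollary}
Every ergodic automorphism of finite positive entropy is isomorphic to a physical
measure, with basin of full volume, on a $C^1$ solenoidal attractor in the solid
torus.
\end{corollary}

\begin{proof}
Take $S$ from (4). For small $\gamma>0$, the map
$(z,w)\mapsto(Sz,\ \gamma w+\frac12e^{2\pi iz})$, $|w|\le1$, is a $C^1$ embedding.
Its attractor is the inverse limit of $S$, on which Lebesgue measure has a unique
invariant lift. For almost every $z$ and every $w$, each limit of the empirical
measures of $(z,w)$ is invariant and projects to Lebesgue measure. Hence it equals
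this lift.
\end{proof}

In~\cite{VZ}, a single graph serves for all ergodic automorphisms, and only the
central measure varies. One may ask whether a single $g$-function could similarly
serve for all automorphisms of a given entropy. In fact, not even a single modulus
of continuity can. Let $\operatorname{var}_n\log g$ be the largest change of
$\log g(a\mid p)$ when $a$ and the last $n$ letters of $p$ are fixed.

For a finite-valued process $y$, let $K_N(\gamma)$ be the least number of balls of
radius $\gamma$, in the normalized Hamming metric, that cover words $y_{[1,N]}$ of
total probability at least $1-\gamma$. We use the known fact that for every positive
sequence $V_N=o(N)$ there are an ergodic finite-valued process of zero entropy and a
number $\gamma>0$ with $\limsup_N V_N^{-1}\log K_N(\gamma)=\infty$
(see~\cite{Se13,Z16}).

\begin{theorem}[absence of a universal modulus]
Let $v_n\downarrow0$ and $0<h<\infty$. There is an ergodic automorphism of entropy
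$h$ that is not isomorphic to any $g$-measure of a regular $g$-function, on any
finite alphabet, with $\operatorname{var}_n\log g=O(v_n)$.
\end{theorem}

\begin{proof}
Put $V_N=1+\sum_{n<N}v_n$, and take $y$ and $\gamma$ as above. Let $T$ be the product
of $y$ with a Bernoulli automorphism of entropy $h$. Suppose that $T$ is generated by
a process $x$ of the stated kind. Then
$H(x_0\mid x_{[-n,-1]})\le h+\operatorname{var}_n\log g$, so
$H(x_{[1,N]})\le Nh+O(V_N)$. Since $y$ has zero entropy,
$H(x_{[1,N]}\mid y)\ge Nh$. Thus the mutual information of $x_{[1,N]}$ and $y$ is
$O(V_N)$.

Choose a finite sliding block code $\hat y$ of $x$ with
$\Pp(\hat y_0\ne y_0)<\gamma^2/8$. The mutual information $\mathcal I_N$ of
$\hat y_{[1,N]}$ and $y_{[1,N]}$ is also $O(V_N)$. Let $Q$ be the law of
$\hat y_{[1,N]}$, and let $Q_z$ be its law given $y_{[1,N]}=z$. By Markov's
inequality, words $z$ of total probability at least $1-\gamma$ have both of the
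following properties: the ball $U_z$ of radius $\gamma/2$ about $z$ has
$Q_z(U_z)\ge1/2$, and the relative entropy of $Q_z$ with respect to $Q$ is at most
$2\mathcal I_N/\gamma$.

For such $z$, the relative entropy is at least $\frac12\log(1/Q(U_z))-\log2$, so
$Q(U_z)\ge\frac14e^{-4\mathcal I_N/\gamma}$. Take a maximal family of such words with
pairwise distances greater than $\gamma$. Their balls $U_z$ are disjoint, and the
balls of radius $\gamma$ about them cover all such words. Hence
$\log K_N(\gamma)\le\log4+4\mathcal I_N/\gamma=O(V_N)$, a contradiction.
\end{proof}

\end{document}
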